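\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\title[Entropy of dispersing billiards]{Entropy and periodic multipliers\\of dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
In 2020 Baladi and Demers constructed the measure of maximal entropy of
a Sinai billiard map. They showed that it differs from the Liouville
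measure unless all non-grazing periodic orbits have the same Lyapunov
exponent, and left open whether this exceptional case occurs. We prove
that it never does. For every planar dispersing billiard on the torus,
with finite or infinite horizon, the periodic exponents are not all
equal, and the Liouville measure maximizes entropy neither for the map
nor for the flow. The proof follows a scheme used by Nielsen for wavelet
packets: an affine piece of the pressure forces a single growth rate on
all products of derivative matrices, and this is refuted by a structural
argument, here at grazing collisions. The entropy statement extends to
finite-horizon dispersing billiards in every dimension, with no
assumption on the complexity of the singularities.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Dispersing billiards}
Let $d\ge2$. A \emph{table} is a nonempty, locally finite,
$\Z^d$-periodic family of pairwise disjoint compact convex bodies in
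$\R^d$, called obstacles. Their boundaries are $C^3$, with positive
definite second fundamental form. A point moves with unit speed outside
the obstacles and reflects elastically. The horizon is \emph{finite} if
every line meets the interior of some obstacle.

Let $M$ be the space, modulo $\Z^d$, of pairs $x=(q,v)$, where $q$ lies on
the boundary of an obstacle with outer normal $\nn(q)$, $|v|=1$, and
\[
 c(x):=\ip{v}{\nn(q)}\ge0.
\]
Write $T$ for the collision map and $\tau\ge\tau_{\min}>0$ for the time
to the next collision. The \emph{Liouville measure} $\mu$ is the
$T$-invariant probability proportional to $c\,dq\,dv$. A collision is
\emph{grazing} if $c=0$. A point $x$ is \emph{regular} if $T^nx$ is
defined and non-grazing for all $n\in\Z$. Almost every point is regular.
Let $\M$ be the set of invariant probabilities carried by regular
points, and $h_\nu$ the entropy of $\nu\in\M$. Call $\nu$ \emph{tame} if
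it is carried by a compact set of regular points.

A function $g\in L^1(\mu)$ is \emph{admissible} if, for some
$C,\alpha>0$,
\begin{equation}\label{eq:adm}
 |g(x)-g(y)|\le C\bigl(|q(x)-q(y)|+|q(Tx)-q(Ty)|\bigr)^\alpha
\end{equation}
whenever lifts of $x$ and $y$ join the same two obstacles. Constants,
$\tau$, and H\"older functions on $M$ are admissible. We write
$S_ng=\sum_{j<n}g\circ T^j$.

\subsection{Maximal entropy and the question}
For $d=2$, let $J$ be the one-step expansion of unstable wave fronts,
defined in \eqref{eq:J} below. If $x$ is regular and $T^nx=x$, the
spectral radius of the derivative is $\rho(D_xT^n)=\exp S_n\log J(x)$.
Sinai's formula \cite[Chapter~3]{CM} reads
\begin{equation}\label{eq:sinai}
 h_\mu=\int\log J\,d\mu<\infty.
\end{equation}
The \emph{geometric pressure} is the convex function
\[
 P(t)=\sup\Bigl\{h_\nu-t\int\log J\,d\nu:\ \nu\in\M,\
 \log J\in L^1(\nu)\Bigr\}\ge(1-t)h_\mu .
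\]
For finite horizon, Baladi and Demers \cite{BD22} proved that there is
$t_*>1$ such that $P$ is real analytic on $(0,t_*)$, and $P(1)=0$.
Their earlier paper \cite{BD20} leaves open the following question,
which was taken up in \cite{DLVY}. The wording is ours.

\begin{question}\label{q:BD}
Is there a table whose Liouville measure has maximal entropy, for the
map or for the flow? Is there a planar table all of whose regular
periodic orbits have the same Lyapunov exponent?
\end{question}

\subsection{Main results}
Both answers are negative in the plane, and the first is negative for
finite horizon in any dimension.

\begin{theorem}\label{thm:plane}
Let $d=2$, with finite or infinite horizon, and let $g$ be admissible.
\begin{enumerate}[label=(\roman*)]
\item There are $n\ge1$ and a regular point $x=T^nx$ with
$\log\rho(D_xT^n)\ne S_ng(x)$.
\item $P(t)>(1-t)h_\mu$ for every $t\ne1$. If the horizon is finite,
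$P$ is strictly convex on $(0,t_*)$.
\item There is a tame measure $\nu$ with
\begin{equation}\label{eq:gap}
 h_\nu-\int g\,d\nu>h_\mu-\int g\,d\mu .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:all}
Let $d\ge2$ and let the horizon be finite. For every admissible $g$
there is $\nu\in\M$ satisfying \eqref{eq:gap}.
\end{theorem}

\begin{corollary}
For every planar table, and for every finite-horizon table in any
dimension, the Liouville measure maximizes entropy neither for the map
nor for the flow. In the plane the periodic Lyapunov exponents are not
all equal, whether measured per collision or per unit time.
\end{corollary}

\begin{proof}
For the map, take $g=0$ in \eqref{eq:gap}. By Abramov's formula, the
flow-invariant measure associated with $\nu$ has entropy
$h_\nu/\int\tau\,d\nu$. Put $h=h_\mu/\int\tau\,d\mu$ and $g=h\tau$. Then
\eqref{eq:gap} says that $h_\nu/\int\tau\,d\nu>h$. The last assertion is
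Theorem~\ref{thm:plane}(i) with $g$ a constant or a multiple of $\tau$.
\end{proof}

\subsection{Previous results}
For geodesic flows of negatively curved surfaces, Katok \cite{K} proved
that the Liouville measure has maximal entropy only in constant
curvature. Question~\ref{q:BD} asks whether billiards have an analogue
of that exceptional case.

For planar maps with finite horizon and sparse recurrence to the
singularities, Baladi and Demers \cite{BD20} constructed a unique
measure of maximal entropy. They showed that it can equal $\mu$ only if
all regular periodic orbits have the same exponent. Flows are treated
in \cite{BCD}. In \cite{BD22}, strict convexity of $P$ is reduced to the
statement that $\log J$ is not cohomologous to a constant. De Simoi,
Leguil, Vinhage and Yang \cite{DLVY} found a further necessary
condition: if the Liouville measure has maximal entropy, then the
Birkhoff normal form is linear at every regular periodic orbit with a
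homoclinic intersection. Such criteria can be tested on a given table.
We know of no earlier argument that applies to all tables, or to
general tables in dimension $d\ge3$. In that range even the known
construction of a Young tower \cite{BT} assumes subexponential
complexity of the singularities.

\subsection{Strategy}
Nielsen \cite{N} proved strict convexity of the matrix pressure for all
Daubechies filters at once. He shows that an affine piece of the
pressure gives every matrix product the same normalized spectral
radius. Instead of computing two different radii, he then applies a
structure theorem of Protasov and Voynov \cite{PV} and finds a
contradiction in the endpoint coefficients of the filter. We carry this
scheme over to the derivative matrices of $T$.
\begin{itemize}
\item \emph{Affine rigidity.} Our matrices do not form a finite family,
so the words come from a Young tower. An affine piece of the pressure
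bounds the normalized growth along these words
(Proposition~\ref{prop:rigid}).
\item \emph{The rigid structure.} The invariant Euclidean norm of
\cite{PV} becomes a measurable norm on the unstable direction that is
expanded at exactly the prescribed rate.
\item \emph{The endpoint obstruction.} No such norm exists near $c=0$.
Transport around a small quadrilateral of stable and unstable curves
multiplies it by a factor close to $4/3$ (Proposition~\ref{prop:nocob}).
\end{itemize}
Summation around such quadrilaterals is a standard device of Liv\v sic
theory \cite{L}. The point here is that near a grazing collision the sum
has a universal nonzero limit.

Sections~\ref{sec:dist}--\ref{sec:proof} concern the plane.
Section~\ref{sec:higher} proves Theorem~\ref{thm:all} independently, by
turning the same quadrilateral directly into a gain of entropy.
Section~\ref{sec:further} contains some remarks.

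\section{Curvature identities and distortion}\label{sec:dist}

Let $d=2$. We use the coordinates $(r,\varphi)$ of \cite{CM}, so that
$r$ is arc length and $c=\cos\varphi$. Let $\K(r)$ be the curvature of
the boundary. For regular $x$, the curvature $\B(x)>0$ of the outgoing
unstable wave front and the expansion $J(x)$ satisfy
\begin{equation}\label{eq:J}
 \B(Tx)=\frac{2\K(Tx)}{c(Tx)}+\frac1{\tau(x)+1/\B(x)},
 \qquad J=1+\tau\B .
\end{equation}
In particular, $0\le\B-2\K/c\le1/\tau_{\min}$. The measure $\mu$ is
ergodic. We use the following facts from \cite[Chapters 4 and 5]{CM},
valid for either type of horizon.

\begin{enumerate}[label=(F\arabic*)]
\item Unstable curves have uniformly bounded curvature and slope
$d\varphi/dr\in[\K,\K+c/\tau_{\min}]$. Stable curves have slope in the
opposite interval. The map $T$ takes unstable curves to unions of
unstable curves, and $T^{-1}$ does the same for stable curves.
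\item The homogeneity strips are
$\{(k+1)^{-2}<\pi/2\mp\varphi<k^{-2}\}$, $k\ge k_0$, together with one
central strip. The homogeneous stable manifold $W^s(x)$ is a stable
curve on which every $T^n$, $n\ge0$, is smooth and has image in a single
strip. On it, $\dist(T^ny,T^nz)\le C\theta^n\dist(y,z)$ with $\theta<1$.
The curve $W^u(x)$ has the same properties for $T^{-1}$.
\item (Absolute continuity.) A $\mu$-null set meets $W^u(y)$ in a set of
zero length for almost every $y$. The union of the curves $W^s$ through
a zero-length subset of an unstable curve is $\mu$-null.
\item (Sinai's fundamental theorem \cite[Section~5.13]{CM}.) Suppose
that the forward orbit of $z$, including $z$, avoids grazing collisions
and the boundaries of the strips. For all $A,\eta>0$ there is a
neighbourhood $U$ of $z$ with the following property. On every unstable
curve $W\subset U$, a proportion at least $1-\eta$ of the points $y$
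have $W^s(y)$ extending to distance $A|W|$ on both sides of $y$.
\end{enumerate}

Our first lemma compares two orbits on one invariant curve. For regular
$x,y$, put $b_n=|\log\B(T^nx)-\log\B(T^ny)|$.

\begin{lemma}\label{lem:dist}
Let $f$ be a linear combination of $\log J$ and an admissible function.
There are $C,\alpha>0$ such that, for regular $x,y$,
\begin{align}
 \sum_{n\ge0}|f(T^nx)-f(T^ny)|&\le C\bigl(b_0+\dist(x,y)^\alpha\bigr)
 \le C'&&\text{if }y\in W^s(x),\label{eq:ds}\\
 b_0+\sum_{n<0}|f(T^nx)-f(T^ny)|&\le C\dist(x,y)^\alpha
 &&\text{if }y\in W^u(x).\label{eq:du}
\end{align}
\end{lemma}

\begin{proof}
In the $k$th strip, $c\asymp k^{-2}$ and $\varphi$ varies by
$O(k^{-3})$. Hence $|\log c(x)-\log c(y)|\le C\dist(x,y)^{1/3}$ within
any strip. By (F2) and \eqref{eq:adm}, the differences of $\log(\K/c)$,
of $\log\tau$ and of the admissible function along the two orbits are at
most $e_n=C\theta^{\alpha|n|}\dist(x,y)^\alpha$ in the relevant range of
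$n$, for a suitable $\alpha$.

In \eqref{eq:J}, the derivatives of $\log\B(Tx)$ with respect to
$\log(\K/c)(Tx)$ and $\log\tau(x)$ have modulus at most one. The
derivative with respect to $\log\B(x)$ is at most
$\theta_1=(1+2\tau_{\min}\min\K)^{-1}<1$. Thus
$b_{n+1}\le\theta_1b_n+e_n+e_{n+1}$. The $b_n$ are bounded, since
$\B\asymp1/c$. Finally, the difference of $\log J$ at time $n$ is at
most $b_n+e_n$. Summing the recursion gives both estimates.
\end{proof}

\section{Affine pressure and a constant expansion rate}\label{sec:rigid}

The following construction is due to Young \cite{Y} for finite horizon
and to Chernov \cite{C} in general.

\begin{theorem}[Young, Chernov]\label{thm:tower}
There are a compact set $\Lambda$ of regular points, pairwise disjoint
compact sets $\Lambda_i\subset\Lambda$, integers $R_i\ge1$, and a
probability $m$ on $\bigcup_i\Lambda_i$ with the following properties.
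Put $R=R_i$ and $F=T^{R_i}$ on $\Lambda_i$.
\begin{enumerate}[label=(\alph*)]
\item $\Lambda$ is the set of intersections of a family of arcs
$\gamma^s$ of homogeneous stable manifolds with a family of arcs
$\gamma^u$ of homogeneous unstable manifolds. Each $\gamma^s$ meets each
$\gamma^u$ exactly once.
\item Each $\Lambda_i$ is a union of sets $\Lambda\cap\gamma^s$. For
$x\in\Lambda_i$, $F\gamma^s(x)\subset\gamma^s(Fx)$ and
$F(\Lambda_i\cap\gamma^u(x))=\Lambda\cap\gamma^u(Fx)$.
\item $m$ is $F$-invariant, $\int R\,dm<\infty$, and $\mu$ is the
normalization of $\sum_{j\ge0}T^j_*(m|_{\{R>j\}})$.
\item For a word $w=i_0\cdots i_{k-1}$, put $R_w=\sum_jR_{i_j}$ and
$\Lambda_w=\bigcap_jF^{-j}\Lambda_{i_j}$. Then
$m(\Lambda_w)\le C\exp(-S_{R_w}\log J(x))$ for all $x\in\Lambda_w$, with
$C$ independent of $w$.
\end{enumerate}
\end{theorem}

We also need a criterion for coboundaries \cite{S}, \cite{AW}.

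\begin{theorem}[Schmidt]\label{thm:tight}
Let $f$ be a real measurable function on an invertible
probability-preserving system. If the distributions of its Birkhoff sums
form a tight family, then $f$ is a measurable coboundary.
\end{theorem}

The next proposition is our form of affine rigidity. In its first
hypothesis, \eqref{eq:sinai} shows that $\mu$ gives the value zero for
every $s$. The hypothesis therefore expresses that the pressure is flat
on a segment in the direction $f$.

\begin{proposition}\label{prop:rigid}
Let $f=\log J-g$ with $g$ admissible. Assume one of the following.
\begin{enumerate}[label=(\Alph*)]
\item $\int f\,d\mu=0$, and for some $s\ne0$ every tame $\nu$ satisfies
$h_\nu+\int(sf-\log J)\,d\nu\le0$.
\item $S_nf(x)=0$ for every regular $x$ with $T^nx=x$.
\end{enumerate}
Then $f=u\circ T-u$ almost everywhere, for a measurable function $u$.
\end{proposition}

\begin{proof}
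Let $x,y\in\Lambda_w$, and let $z$ be the intersection of $\gamma^s(x)$
and $\gamma^u(y)$. Then $z\in\Lambda_w$, and $T^{R_w}z$ and $T^{R_w}y$
lie on one arc $\gamma^u$. By Lemma~\ref{lem:dist}, the oscillations of
$S_{R_w}f$ and $S_{R_w}\log J$ on $\Lambda_w$ are bounded independently
of $w$. Define $X_k=S_{R_w}f$ on $\Lambda_w$, for words of length $k$.
These are the Birkhoff sums of $X_1$ under $F$. We claim that
\begin{equation}\label{eq:L1}
 \sup_k\int|X_k|\,dm<\infty .
\end{equation}
By (b) and hyperbolicity, $\Lambda_w$ contains a fixed point of
$T^{R_w}$. Under (B) the $X_k$ are therefore uniformly bounded.

Assume (A). Put $\psi=sf-\log J$ and
$\psi_w=\inf_{\Lambda_w}S_{R_w}\psi$, so that
$\psi_{ww'}\ge\psi_w+\psi_{w'}$. Let $\mathcal W$ be a finite nonempty
set of words with the same value $R_w=n$. None of them is a prefix of
another, so the compact sets $\Lambda_w$ are disjoint. The points whose
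forward $T^n$-orbit stays in their union form a compact set. On it $T^n$
is continuous and has the full shift over $\mathcal W$ as a factor.
Lift the Bernoulli measure with weights proportional to $e^{\psi_w}$ to
an invariant measure on this set, and average the lift over
$T^0,\dots,T^{n-1}$. The result is a tame measure $\nu$ with
\[
 \log\sum_{w\in\mathcal W}e^{\psi_w}
 \le n\Bigl(h_\nu+\int\psi\,d\nu\Bigr)\le0 .
\]
Hence $\sum_{R_w=n}e^{\psi_w}\le1$ for every $n$.

For $0<z<1$, put $Y_k(z)=\sum_{|w|=k}z^{R_w}e^{\psi_w}$. Then
$Y_k(z)^j\le Y_{jk}(z)\le1/(1-z)$ for all $j$, so $Y_k(z)\le1$. Letting
$z\to1$ and using (d), we obtain
\[
 \int e^{sX_k}\,dm\le C\sum_{|w|=k}e^{\psi_w}\le C .
\]
By (c), $\int X_k\,dm=0$. Thus $\int|sX_k|\,dm=2\int(sX_k)^+\,dm\le2C$,
which proves \eqref{eq:L1}.

By Theorem~\ref{thm:tight}, $X_1$ is a coboundary on the natural
extension of $(F,m)$. The lift of $f$ to the tower of height $R$ over
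this extension is then a coboundary too, so its Birkhoff sums are tight.
By (c) they have the same distributions as the sums $S_nf$ under $\mu$.
A second application of Theorem~\ref{thm:tight} completes the proof.
\end{proof}

\section{From grazing collisions to a cross-ratio}\label{sec:graze}

We now show that the conclusion of Proposition~\ref{prop:rigid} is
impossible. The images of the line $\varphi=\pi/2$ under $T^n$, $n\ne0$,
are countable unions of strictly monotone curves. Each of these curves
meets a horizontal line at most once. We can therefore choose
$x_0=(r_0,\pi/2)$ such that all $T^nx_0$, $n\ne0$, are defined and avoid
grazing collisions and the boundaries of the strips.

For small $\delta>0$, introduce the coordinates
\[
 X=\K(r_0)(r-r_0)/\delta,\qquad Y=(\pi/2-\varphi)/\delta,
\]
and let $Q_\delta=\{|X|\le2,\ \frac12\le Y\le4\}$. In this section
$o(1)$ refers to $\delta\to0$ and is uniform on $Q_\delta$. By (F1),
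stable curves in $Q_\delta$ have slope $dY/dX=1+o(1)$, and unstable
curves have slope $-1+o(1)$. Also $c=\delta Y(1+o(1))$.

Call $x\in Q_\delta$ \emph{long} if it lies on two arcs
$V^s(x),V^u(x)\subset Q_\delta$, each with both endpoints on
$\partial Q_\delta$, such that
\[
 TV^s(x)\subset W^s(Tx),\qquad T^{-1}V^u(x)\subset W^u(T^{-1}x).
\]

\begin{lemma}\label{lem:long}
The long points fill a proportion $1-o(1)$ of $Q_\delta$.
\end{lemma}

\begin{proof}
The collision $Tx_0$ is transversal, so $T$ is $C^2$ near $x_0$ up to
the boundary of $M$. With the subscript $1$ denoting values at $Tx$,
\[
 D_xT=-\frac1{c_1}\begin{pmatrix}\tau\K+c&\tau\\
 \tau\K\K_1+\K c_1+\K_1c&\tau\K_1+c_1\end{pmatrix}
\]
\cite[Chapter~2]{CM}. Near $x_0$ this matrix is bounded, and it changes
the length of vectors of positive slope by a factor comparable to one.

Foliate the rectangle $\{|X|\le3,\ \frac14\le Y\le5\}$ by the integral
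curves of $d\varphi/dr=\K(r)$. Those that meet $Q_\delta$ have length
comparable to $\delta$. Their images are unstable curves of comparable
length, and they shrink to $Tx_0$. Fix $A$. By (F4), for a proportion
$1-o(1)$ of the points $x$ on each curve, $W^s(Tx)$ extends to distance
$A\delta$ on both sides of $Tx$.

The set $TQ_\delta$ has diameter $O(\delta)$, and stable curves are
monotone. For large $A$, and $x\in Q_\delta$ as above, $W^s(Tx)$
therefore leaves $TQ_\delta$ on both sides. Since $T$ is a
diffeomorphism near $Q_\delta$, pulling back gives $V^s(x)$. Fubini's
theorem and time reversal finish the proof.
\end{proof}

\begin{proposition}\label{prop:nocob}
If $g$ is admissible, then $f=\log J-g$ is not a measurable coboundary.
\end{proposition}

\begin{proof}
Suppose that $f=u\circ T-u$. By Lusin's theorem, $u$ is continuous on a
compact set $E$ with $\mu(E)>3/4$. Let $\Omega$ be an invariant
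full-measure set of regular points on which the equation holds, and
whose forward and backward orbits visit $E$ with frequency $\mu(E)$.

If $x,y\in\Omega$ and $\dist(T^nx,T^ny)\to0$ as $n\to+\infty$, both
orbits lie in $E$ at infinitely many common times. Along these times
$u(T^nx)-u(T^ny)\to0$. The same holds as $n\to-\infty$. Hence, for a
long point $x\in\Omega$ and for $y\in\Omega$,
\begin{align}
 u(x)-u(y)&=-\sum_{n\ge0}\bigl(f(T^nx)-f(T^ny)\bigr)
 &&\text{if }y\in V^s(x),\label{eq:hs}\\
 u(x)-u(y)&=\sum_{n<0}\bigl(f(T^nx)-f(T^ny)\bigr)
 &&\text{if }y\in V^u(x).\label{eq:hu}
\end{align}

Consider \eqref{eq:hu}. Applying \eqref{eq:du} to $T^{-1}x$ and
$T^{-1}y$ shows that the terms with $n\le-2$ sum to $o(1)$, and that
$b_{-1}=o(1)$. By \eqref{eq:adm} and $J=1+\tau\B$, the term $n=-1$ is
$o(1)$ as well. Thus
\begin{equation}\label{eq:u1}
 u(x)-u(y)=o(1)\qquad(y\in V^u(x)).
\end{equation}

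Now consider \eqref{eq:hs}. On $Q_\delta$ we have
$\B=2\K/c+O(1)\to\infty$. By \eqref{eq:J}, the value of $\B\circ T$
tends to a positive limit that depends only on $x_0$. So $b_1=o(1)$, and
by \eqref{eq:ds} the terms with $n\ge1$ sum to $o(1)$. For $n=0$, the
function $g$ has oscillation $o(1)$ on $Q_\delta$, while
\[
 \log J=\log\bigl(2\K(r_0)\tau(x_0)/\delta\bigr)-\log Y+o(1).
\]
Thus
\begin{equation}\label{eq:u2}
 u(x)-u(y)=\log\frac{Y(x)}{Y(y)}+o(1)\qquad(y\in V^s(x)).
\end{equation}

By Lemma~\ref{lem:long}, there are sets of positive measure of long
points $x_1,x_3\in\Omega$ with coordinates $(-1,2)+o(1)$ and
$(1,2)+o(1)$, respectively. The slope estimates give intersection points
\[
 x_2\in V^s(x_1)\cap V^u(x_3),\qquad x_4\in V^u(x_1)\cap V^s(x_3),
\]
with coordinates $(0,3)+o(1)$ and $(0,1)+o(1)$. By (F3), the complement
of $\Omega$ has zero length on $TV^u(x_3)$ for almost every $x_3$. By
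(F3) again, $x_2\in\Omega$ for almost every pair $(x_1,x_3)$. The same
holds for $x_4$. Choose such a pair, and add \eqref{eq:u1} and
\eqref{eq:u2} around the quadrilateral $x_1x_2x_3x_4$. This gives
\[
 0=\log\frac23+\log\frac21+o(1)=\log\frac43+o(1),
\]
which is false for small $\delta$.
\end{proof}

\section{Strict convexity and proof of the planar theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
By Proposition~\ref{prop:nocob}, hypotheses (A) and (B) of
Proposition~\ref{prop:rigid} fail for every admissible $g$. The failure
of (B) is part~(i).

For part~(iii), put $\beta=h_\mu-\int g\,d\mu$ and $f=\log J-g-\beta$.
By \eqref{eq:sinai}, $f$ has mean zero. The failure of (A) for $s=1$
gives a tame $\nu$ with $h_\nu-\int g\,d\nu>\beta$.

For part~(ii), take $f=\log J-h_\mu$ and $s=1-t$. The failure of (A)
gives a tame $\nu$ with $h_\nu-t\int\log J\,d\nu>(1-t)h_\mu$. Now let
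the horizon be finite, and suppose that $P$ is affine on a subinterval
of $(0,t_*)$. By analyticity it is affine on all of $(0,t_*)$. It then
coincides there with its supporting line $(1-t)h_\mu$ at $t=1$, contrary
to what we have just proved. So $P$ is strictly convex on $(0,t_*)$.
\end{proof}

\section{Higher dimensions}\label{sec:higher}

Let $d\ge2$ and let the horizon be finite. We take two independent
orbits and let them exchange futures at some of the times when they
occupy opposite corners of a quadrilateral near the grazing set. This
adapts the Lanford--Ruelle argument \cite{LR} that equilibrium states
are Gibbs. The auxiliary tools are versions of familiar ones: the
variational description of orbits \cite{St}, the monotone form
$\ip{dq}{dv}$ \cite{LW}, and the tail estimate of Sinai and Chernov
\cite{SC}. We prove what we need.

Unless stated otherwise, the positive constants $C$, $\gamma$ and
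$\theta<1$ depend only on the table and on $g$.

\subsection{Chains and hyperbolicity}
By compactness, $\tau$ is bounded. There are also $k$ and $c_*>0$ such
that any $k$ consecutive collisions include one with $c\ge c_*$.
Otherwise a limit of orbit segments would be a line missing the
interiors of all obstacles.

The \emph{symbol} of $x$ is the ordered pair of obstacles that it joins,
modulo $\Z^d$. There are finitely many symbols. A sequence of
compatible symbols, or \emph{itinerary}, determines a sequence of
obstacles $O_n$ up to translation. A \emph{chain} for it is a sequence
$q_n\in O_n$ such that, with $\tau_n=|q_{n+1}-q_n|$ and
$v_n=(q_{n+1}-q_n)/\tau_n$,
\begin{equation}\label{eq:chain}
 \ip{v_n-v_{n-1}}{q-q_n}\le0\qquad\text{for all }q\in O_n .
\end{equation}
Orbits are chains. Every itinerary has a chain: minimize
$\sum_{|n|\le N}\tau_n$ and take a limit point. If $v_n\ne v_{n-1}$,
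then \eqref{eq:chain} says that $q_n\in\partial O_n$ and that the chain
makes a non-grazing reflection there. A chain may, however, pass
straight through $O_n$ or cross other obstacles.

Let $\ell_n$ be the oriented line through $q_n$ with direction $v_n$.
Fix a Riemannian distance $D$ on the space of oriented lines. We always
translate the obstacles under discussion into a fixed bounded set. Then
$D(\ell,\ell')\asymp|v-v'|+\dist(q',\ell)$ for any $q'\in\ell'$ in that
set.

For two chains with common obstacles, write $\Delta$ for differences and
put
\[
 D_n=D(\ell_n,\ell_n'),\qquad
 Q_n^-=\ip{\Delta v_{n-1}}{\Delta q_n},\qquad
 Q_n^+=\ip{\Delta v_n}{\Delta q_n}.
\]
The identity $\ip{v-v'}{v}=\frac12|v-v'|^2$ for unit vectors gives
$|Q_n^+|+|Q_{n+1}^-|\le CD_n^2$.

\begin{lemma}\label{lem:hyp}
Suppose that a regular orbit and a chain have the same obstacles for
$m\le n\le m'$, where $m'-m>k$. Then
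\begin{gather}
 D_n\le C\bigl(\theta^{n-m}D_m+\theta^{m'-n}D_{m'-1}\bigr)
 \qquad(m\le n<m'),\label{eq:decay}\\
 Q_m^+\le-\gamma D_m^2+C\theta^{m'-m},\qquad
 Q_{m'}^-\ge\gamma D_{m'-1}^2-C\theta^{m'-m}.\label{eq:cone}
\end{gather}
\end{lemma}

\begin{proof}
Unprimed quantities refer to the orbit, so
$v_n-v_{n-1}=2c_n\nn(q_n)$. Positive curvature gives
\begin{equation}\label{eq:convex}
 \ip{\nn(q)}{q'-q}\le-\gamma|q'-q|^2\qquad(q\in\partial O,\ q'\in O).
\end{equation}
This inequality, \eqref{eq:chain} and the definition of $v_n$ yield
\begin{equation}\label{eq:mono}
 Q_n^+-Q_n^-\ge\gamma c_n|\Delta q_n|^2,\qquad
 Q_{n+1}^--Q_n^+=\tfrac12(\tau_n+\tau_n')|\Delta v_n|^2 .
\end{equation}
In particular, the sequence $Q_m^+,Q_{m+1}^-,Q_{m+1}^+,\dots$ is
nondecreasing.

The vector $\Delta q_n$ is within $CD_{n-1}$ of a multiple of $v_{n-1}$,
and $|v_n-v_{n-1}|=2c_n$. Hence
$D_n\le C(D_{n-1}+|\Delta v_n|+c_n|\Delta q_n|)$. The corresponding
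bound for $D_{n-1}$ in terms of $D_n$ follows in the same way. If
$c_n\ge c_*$, then $D_n\le C(|\Delta v_n|+c_n|\Delta q_n|)$. One of the
collisions $j+1,\dots,j+k$ is of this kind. Thus \eqref{eq:mono} gives
\begin{equation}\label{eq:window}
 \max_{j\le n\le j+k}D_n^2\le C\,(Q_{j+k+1}^--Q_j^+)
 \qquad(m\le j,\ j+k<m').
\end{equation}
So the increment of $Q$ over such a window is at least a fixed multiple
of $|Q|$ at either end. The positive part of $Q$ therefore decays
geometrically backwards, and the negative part forwards:
\[
 -C\theta^{2(n-m)}D_m^2\le Q_n^\pm\le C\theta^{2(m'-n)}D_{m'-1}^2 .
\]
Inserting this in \eqref{eq:window} gives \eqref{eq:decay}. The first
and last windows give \eqref{eq:cone}, since all $D_n$ are bounded.
\end{proof}

Letting $m\to-\infty$ and $m'\to\infty$ shows that a regular orbit is
determined by its itinerary. Hence, for $\nu\in\M$, $h_\nu$ is the
entropy of the itinerary process.

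We also note that two regular orbits with the same $n$th symbol satisfy
\begin{equation}\label{eq:sqrt}
 |\Delta q_n|+|\Delta q_{n+1}|\le CD_n^{1/2}.
\end{equation}
Indeed, after interchanging the orbits if necessary,
$q_n'-q_n=sv_n+O(D_n)$ with $s\ge0$. Since $\ip{\nn(q_n)}{v_n}\ge0$,
\eqref{eq:convex} gives $|\Delta q_n|^2\le CD_n$. The other endpoint is
treated by time reversal.

\subsection{Coordinates near the grazing set}
Fix an obstacle $O$, and let $\Sigma$ be the unit tangent bundle of
$\partial O$. For $\xi=(q,e)\in\Sigma$, let $\ell(\xi)$ be the tangent
line. By positive curvature, $\xi\mapsto\ell(\xi)$ embeds $\Sigma$ as a
hypersurface in the space of lines.

\begin{lemma}\label{lem:double}
For almost every $\xi\in\Sigma$, the orbit of the grazing collision
$\xi$ has no other grazing collision.
\end{lemma}

\begin{proof}
Suppose not. After reversing time if necessary, there is a set of $\xi$
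of positive measure whose next tangency is with the same obstacle $O'$,
after the same list of transversal reflections. These reflections define
a local symplectic diffeomorphism of the space of lines. At a density
point, its derivative maps the tangent space of $\ell(\Sigma)$ onto that
of the hypersurface of lines tangent to $O'$.

In terms of transversal Jacobi fields $(dq,dv)$ at the point of
tangency, each of these tangent spaces is $\{\ip{dq}{\nn}=0\}$. Its
symplectic orthogonal is spanned by $(0,\nn)$. So some nonzero Jacobi
field has $dq=0$ at both tangencies. This is impossible, since
$\ip{dq}{dv}$ grows at rate $|dv|^2$ in free flight and does not
decrease at reflections.
\end{proof}

Choose $\xi_0$ as in the lemma. Every line sufficiently close to
$\ell(\xi_0)$ crosses the preceding and following obstacles uniformly
transversally, and meets no obstacle other than $O$ between them. We
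work in such a neighbourhood.

Consider the $C^1$ vector field
\[
 \dot q=e/\mathrm{II}_q(e,e),\qquad \dot e=-\nn(q)
\]
on $\Sigma$, where $\mathrm{II}$ is the second fundamental form. Take
flow-box coordinates $\xi=(\sigma,\omega)\in\R^{2d-4}\times\R$ near
$\xi_0$, with $\omega$ the flow time. For $d=2$ there is no $\sigma$.

A collision near $\xi_0$ is described by $(\xi,c)$. Its outgoing and
incoming velocities are $v^\pm=\sqrt{1-c^2}\,e\pm c\,\nn$. Put
$a=\omega+c$ and $b=\omega-c$, and use $(\sigma,a,b)$ as coordinates.
Taylor's formula along the flow shows that the incoming and outgoing
lines $\ell^\mp$ satisfy
\begin{equation}\label{eq:normal}
 D(\ell^-,\ell(\sigma,a))+D(\ell^+,\ell(\sigma,b))\le Cc^2 .
\end{equation}
In these coordinates
\begin{equation}\label{eq:density}
 d\mu\asymp(a-b)\,d\sigma\,da\,db .
\end{equation}

For regular $x$, define the \emph{clearance} $z_n(x)$ as the supremum of
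the $z$ with the following property: every line within distance $z$ of
$\ell_n$ crosses the interiors of $O_n$ and $O_{n+1}$, in this order,
and meets no obstacle between them. Rotating $\ell_n$ about an endpoint
shows that $z_n\le C\min(c_n,c_{n+1})$. For each symbol, $\mu$ is a
smooth measure on lines. If $z_0<z$, then $\ell_0$ is within distance
$z$ of one of finitely many compact hypersurfaces of tangent lines.
Hence $\mu\{z_n<z\}\le Cz$.

Let $K$ be a large constant, fixed below. Let $A_\delta$ be the set of
collisions with $\xi$ in a fixed coordinate cube about $\xi_0$ and
$c\le2\delta$. Then $\mu(A_\delta)\asymp\delta^2$. Call a regular
$x\in A_\delta$ \emph{good} if
\[
 z_n(x)\ge K\delta^2\theta^{|n|}\qquad\text{for all }n\ne-1,0 .
\]

\begin{lemma}\label{lem:good}
The points of $A_\delta$ that are not good have measure $o(\delta^2)$ as
$\delta\to0$.
\end{lemma}

\begin{proof}
The conditions with $|n|>N$ fail on a set of measure at most
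$CK\delta^2\theta^N$. By Lemma~\ref{lem:double}, the cube contains a
compact set, of measure as close to full as we wish, whose points have
no second tangency. For $\xi$ in that set and small $c$, continuity
bounds $z_n$ away from zero for $|n|\le N$, $n\ne-1,0$. Let
$\delta\to0$, then exhaust the cube, and finally let $N\to\infty$.
\end{proof}

\subsection{Exchanging futures}
Fix a small $\eps>0$, and let $\delta$ be sufficiently small in terms of
$\eps$. For a cube $\Omega\subset\R^{2d-4}$ of side $\delta^2$ and an
interval $I$ of length $\eps\delta$, put $I'=I+\delta-2\eps\delta$ and
\[
 \Pi=\Omega\times(I+\delta)\times I,\qquad
 \Pi'=\Omega\times(I+2\delta)\times I' .
\]
On both boxes $c\asymp\delta$. By \eqref{eq:density}, both have measure
comparable to $\kappa:=\eps^2\delta^{4d-5}$.

Disjoint translates of $\Pi\cup\Pi'$ fill a proportion at least
$\gamma\eps^2$ of $A_\delta$. By Lemma~\ref{lem:good}, we may choose
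$\Omega$ and $I$ so that the sets $G\subset\Pi$ and $G'\subset\Pi'$ of
good points fill at least half of their boxes.

Let $R$ and $R'$ be the closed $C_1\delta^2$-neighbourhoods of
\[
 \Omega\times(I+\delta)\times I'\qquad\text{and}\qquad
 \Omega\times(I+2\delta)\times I,
\]
respectively. Here $C_1$ is a constant, independent of $\eps$ and
$\delta$, supplied by the next proof. On $R$ we have
$a-b\asymp\eps\delta$. Therefore $\mu(R)\le C\eps\kappa$ and
$\mu(R')\le C\kappa$, and
\begin{equation}\label{eq:pp}
 p':=2\mu(R)\mu(R')\le C\eps p,\qquad\text{where }p:=2\mu(G)\mu(G').
\end{equation}
This inequality plays the role of the cross-ratio of
Section~\ref{sec:graze}.

\begin{lemma}\label{lem:splice}
There is $L=L(\delta)$ with the following property. Let $x,y$ be
regular, and let $\mathcal T\subset\Z$ have gaps at least $L$. Suppose
that for every $i\in\mathcal T$ one of $T^ix,T^iy$ lies in $G$ and the
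other in $G'$. Form two new itineraries by exchanging the futures of the
two given ones at every $i\in\mathcal T$.

Then the new itineraries belong to regular orbits. At each
$i\in\mathcal T$, one new orbit lies in $R$ and the other in $R'$. The
$n$th line of each new orbit is within distance
\begin{equation}\label{eq:shadow}
 C\delta^2\theta^{\dist(n,\mathcal T)}
\end{equation}
of the $n$th line of the old orbit from which its $n$th symbol is taken.
\end{lemma}

\begin{proof}
Take a chain for one of the new itineraries, and fix $i\in\mathcal T$.
Suppose that the chain follows $x$ before time $i$ and $y$ after it.
Write $T^ix=(\sigma,a,b)$ and $T^iy=(\sigma',a',b')$. Then
$|\sigma-\sigma'|\le C\delta^2$ and $\eps\delta\le a-b'\le3\delta$.
Let $*$ denote the collision $(\sigma,a,b')$. By \eqref{eq:normal}, its
incoming line is within $C\delta^2$ of that of $T^ix$, and its outgoing
line is within $C\delta^2$ of that of $T^iy$.

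Let $q,v^\pm$ be the data of the chain at time $i$. Let $D^-$ be the
distance of its incoming line from that of $T^ix$, and $D^+$ the
distance of its outgoing line from that of $T^iy$. For large $L$,
\eqref{eq:cone} gives
\begin{equation}\label{eq:two}
 \begin{aligned}
 \ip{v^--v_x^-}{q-q_x}&\ge\gamma(D^-)^2-\delta^4,\\
 \ip{v^+-v_y^+}{q-q_y}&\le-\gamma(D^+)^2+\delta^4 .
 \end{aligned}
\end{equation}
Replacing $x$ by $*$ changes the first inner product by
\[
 \ip{v^--v_x^-}{q_x-q_*}+\ip{v_x^--v_*^-}{q-q_*}.
\]
Here $q_x-q_*=sv_x^-+O(\delta^2)$ with $s=O(\delta)$, and
$q-q_*=s'v_*^-+O(D^-+\delta^2)$ with $s'=O(1)$. Using
$\ip{v-v'}{v}=\frac12|v-v'|^2$, we see that the change is
$O(\delta(D^-)^2+\delta^2D^-+\delta^4)$. The same applies to the second
inner product, with $D^+$.

By \eqref{eq:chain} for the chain and for $*$,
\[
 \ip{v^+-v_*^+}{q-q_*}\ge\ip{v^--v_*^-}{q-q_*}.
\]
Together with \eqref{eq:two}, and with $\bar D=\max D^\pm$, this gives
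$\gamma\bar D^2\le C(\delta\bar D^2+\delta^2\bar D+\delta^4)$. Hence
$\bar D\le C\delta^2$. Applying \eqref{eq:decay} between consecutive
points of $\mathcal T$ proves \eqref{eq:shadow} for the chain. For
unbounded gaps we pass to the limit in Lemma~\ref{lem:hyp}.

It remains to show that the chain is an orbit. Both old orbits are good
at every point of $\mathcal T$. So for each segment not adjacent to a
point of $\mathcal T$, we have $D_n\le(C/K)z_n$. The constant in
\eqref{eq:shadow} does not depend on $K$, and we now fix $K$ large.
Since $z_n\le C\min(c_n,c_{n+1})$, the velocity of the chain changes at
each collision between two such segments. It also changes at the times
$i\pm1$, $i\in\mathcal T$, where the old collision is uniformly
transversal. At time $i$,
\[
 |v^+-v^-|\ge\tfrac12(a-b')-C\delta^2>0 .
\]
Thus the chain makes a non-grazing reflection at every time. Its
segments meet no other obstacles, by the definition of clearance and,
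next to $\mathcal T$, by the choice of the neighbourhood of $\xi_0$. It
is therefore a regular orbit.

Finally, its collision at time $i$ has $c=O(\delta)$. Its incoming and
outgoing lines are within $C\delta^2$ of $\ell(\sigma,a)$ and
$\ell(\sigma,b')$. By \eqref{eq:normal}, and because $\ell$ is an
embedding, its coordinates are $(\sigma,a,b')+O(\delta^2)$. This fixes
$C_1$. The collision lies in $R$ if $T^ix\in G$, and in $R'$ if
$T^ix\in G'$.
\end{proof}

\subsection{The gain in entropy}
\begin{proof}[Proof of Theorem~\ref{thm:all}]
Fix $\eps$, $\delta$ and $L$ as above. We introduce a parameter
$\eta\to0$. Error terms in $\eta$ may depend on $\eps$ and $\delta$, but
the constants $C$ do not.

Let $x,y$ be independent with law $\mu$. Call $n$ a \emph{candidate} if
one of $T^nx,T^ny$ lies in $G$ and the other in $G'$. This has
probability $p$. Mark each candidate independently with probability
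$\eta$. Let $\mathcal T$ consist of the marked times with no other mark
within distance $L$. Then
\[
 \lambda:=\Pr(0\in\mathcal T)=p\eta+O(\eta^2).
\]
There are two sequences $s\in\{0,1\}^\Z$ with $s_{n-1}\ne s_n$ exactly
for $n\in\mathcal T$. Choose one of them uniformly at random. Let $x'$
be the regular orbit, given by Lemma~\ref{lem:splice}, whose $n$th
symbol is that of $x$ if $s_n=0$ and that of $y$ if $s_n=1$. Let $y'$ be
the complementary orbit. The construction is stationary and symmetric,
so $x'$ and $y'$ have the same law $\nu\in\M$.

Let $Z$ and $Z'$ be the itinerary processes of the pairs $(x,y)$ and
$(x',y')$, and let $S$ be the indicator process of $\mathcal T$. Given
$S$ and the single bit $s_0$, each of $Z,Z'$ determines the other. The
entropy rates therefore satisfy
\begin{equation}\label{eq:balance}
 2h_\mu+h(S\mid Z)=h(Z')+h(S\mid Z')\le2h_\nu+h(S\mid Z').
\end{equation}

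Write $H$ for the binary entropy function. Given $Z$, the marks have
entropy rate $pH(\eta)$. The discarded marks have density $O(\eta^2)$,
and hence entropy rate $o(\eta)$. Thus
\begin{equation}\label{eq:lower}
 h(S\mid Z)\ge p\eta\log(e/\eta)-o(\eta).
\end{equation}

Let $E$ be the event that one of $x',y'$ lies in $R$ and the other in
$R'$. It is determined by $Z'$, and it contains the event
$0\in\mathcal T$. By \eqref{eq:shadow} and \eqref{eq:sqrt}, the
unordered pair $\{x',y'\}$ converges in probability to $\{x,y\}$ as
$\eta\to0$. Since $R$ and $R'$ are closed, $\Pr(E)\le p'+o(1)$. Using
$H(t)\le t\log(e/t)$, we obtain
\begin{equation}\label{eq:upper}
 h(S\mid Z')\le\Pr(E)\,H\Bigl(\frac{\lambda}{\Pr(E)}\Bigr)
 \le p\eta\log\frac{ep'}{p\eta}+o(\eta).
\end{equation}
Combining \eqref{eq:balance}--\eqref{eq:upper} with \eqref{eq:pp} gives
\[
 2(h_\nu-h_\mu)\ge p\eta\log\frac1{C\eps}-o(\eta).
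\]

The old orbit that $x'$ follows at time zero has law $\mu$. Moreover,
$\Pr(\dist(0,\mathcal T)=j)\le2\lambda$ for each $j$. By
\eqref{eq:adm}, \eqref{eq:sqrt} and \eqref{eq:shadow},
\[
 \Bigl|\int g\,d\nu-\int g\,d\mu\Bigr|
 \le C\lambda\sum_{j\ge0}\theta^{\alpha j/2}\le Cp\eta+o(\eta).
\]
The constants $C$ in the last two estimates are independent of $\eps$.
Choosing first $\eps$, then $\delta$, and then $\eta$ small gives
\eqref{eq:gap}.
\end{proof}

\section{Further observations}\label{sec:further}

\subsection{The source of the obstruction}
Formula \eqref{eq:density} explains both proofs. Near a grazing
collision, $a$ records the past and $b$ records the future. An
equilibrium state of an admissible potential would have to make them
nearly independent on small scales. The Liouville density $a-b$ is not a
product of a function of $a$ and a function of $b$, and this feature
survives rescaling. It does not depend on the shape or position of the
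obstacles, which is why no periodic orbit has to be computed.

\subsection{Singularity}
The measures of maximal entropy constructed in \cite{BD20,BCD} are
ergodic, and so is the Liouville measure of a planar table. By
Theorem~\ref{thm:plane}(iii), each of them is therefore singular with
respect to the corresponding Liouville measure.

\subsection{Cases not covered}
For $d\ge3$ we do not prove strict convexity of the pressure, nor do we
treat infinite horizon, where \eqref{eq:window} is unavailable. The
method needs grazing orbits, so it says nothing about open billiards
satisfying the no-eclipse condition. We also give no lower bound for the
entropy gap that is uniform over tables.

\end{document}
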